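\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\adj}{\operatorname{adj}}
\newcommand{\coker}{\operatorname{coker}}

\title{Torsion, traces, and the undecidability of\\ the realization problem for link polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

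\begin{abstract}
We prove that no algorithm decides whether a Laurent polynomial is the multivariable Alexander polynomial of a link, even when the number of components is fixed at a sufficiently large value. The characterization of link polynomials asked for by Fox in 1962 therefore cannot be given by conditions that one can check. The proof expresses the torsion of a link exterior as a trace on an exterior algebra, and shows that recovering a link from this trace requires solving an arbitrary Diophantine equation. The polynomials we use satisfy the symmetry and divisibility conditions of Torres, and are congruent to link polynomials modulo every integer.
\end{abstract}

\section{Introduction}

In \cite{Se}, Seifert shows that a Laurent polynomial $\Delta(t)$ is the Alexander polynomial of a knot exactly when it is symmetric and $\Delta(1)=\pm1$. For a link $L=K_1\cup\dots\cup K_n$ the Alexander polynomial has one variable for each component, and Torres \cite{To} found necessary conditions of the same kind. When $n\geq3$ they read
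\begin{equation}\label{torres}
\Delta_L(t_1^{-1},\dots,t_n^{-1})\doteq\Delta_L(t_1,\dots,t_n),\qquad
\Delta_L|_{t_i=1}\doteq(\lambda_i-1)\,\Delta_{L\setminus K_i},
\end{equation}
where $\lambda_i=\prod_{j\neq i}t_j^{\lk(K_i,K_j)}$ and $\doteq$ means equality up to a unit. The problem of characterizing link polynomials among all Laurent polynomials is on Fox's list \cite{Fo} of 1962.

The one-variable specialization was characterized by Hosokawa \cite{Ho}. Most later work concerns two components. Levine \cite{Le} proved that the Torres conditions suffice when the linking number is $\pm1$. Bailey \cite{Ba} described the presentation matrices that occur, and settled linking number zero. Using Bailey's matrices, Hillman \cite{H1} found a further necessary condition, showing that the Torres conditions do not suffice in general, and Platt \cite{Pl} extended his examples. See \cite{H2} for an account. To our knowledge it has remained open whether some longer list of conditions gives a characterization.

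The aim of this paper is to show that no checkable list does: for large $n$, the set of Alexander polynomials of $n$--component links is not recursive.

One step in our argument resembles the method by which Mark \cite{Ma}, following Donaldson \cite{Do}, identifies the Seiberg--Witten invariant of a closed 3--manifold with its torsion. He cuts the manifold along a level surface of a circle-valued function, puts the result in a standard form, and evaluates a graded trace on a space built from the exterior algebra of the first cohomology of the surface. The answer is a zeta function times the determinant of a matrix indexed by the handles. We use a formula of the same type for link exteriors, with twisted coefficients and no gauge theory. It has the shape
\begin{equation}\label{shape}
\Delta_L\doteq(t-1)^m\det A\,\sum_j(z-1)^{N-j}\,\Tr{\textstyle\bigwedge^j}\big((z\sigma-\sigma^*)\,W^*A^{-1}W\big).
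\end{equation}
Here $\sigma$ depends only on the level surface, $A$ records how a family of surgery curves link each other, and $W$ records their homology classes in the surface.

We then read (\ref{shape}) backwards. The polynomial sees only $\det A$ and the product $\Theta=W^*A^{-1}W$. For suitable $\Theta$ we show that \emph{every} link with the same polynomial yields a factorization of $\Theta$ through a matrix with essentially the same determinant. Realizing the polynomial thus amounts to factoring a given matrix of polynomials through a free module of given rank, and we show that this is as hard as Hilbert's tenth problem.

\begin{rem}
The number of components in our examples is fixed but large, and we have not estimated it. We prove nothing about links with few components; in particular the case $n=2$ remains open.
\end{rem}

Several ingredients are borrowed. Building links by surgery on null-homologous curves goes back to Levine \cite{Le} and Bailey \cite{Ba}, and (\ref{shape}) is a relative of the string link formula of Kirk, Livingston and Wang \cite{KLW}. Factoring a rational matrix through a ``state space'' is the realization problem of systems theory \cite{Ka}. We recover a matrix from its principal minors by a theorem of Loewy \cite{Lo}. That invariant subspaces and matrix factorizations can encode polynomial equations is an idea found, in other settings, in work of Reineke \cite{Re} and Shitov \cite{Sh}. The use of ternary forms to detect integrality is due to J~Robinson \cite{Ro}.

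\section{Statement of results}

We first fix notation and recall the theorem on which the undecidability rests.

\subsection{Alexander polynomials}

Links are ordered and oriented, and have $n\geq2$ components. Let $\Lambda=\Z[t_1^{\pm1},\dots,t_n^{\pm1}]$, with field of fractions $Q(\Lambda)$. A bar denotes the involution $t_i\mapsto t_i^{-1}$. For a matrix $A$ we write $A^*=\bar A^T$, and $A(1)$ for the result of setting all variables equal to 1. We call $A$ \emph{hermitian} if $A^*=A$.

Let $L$ be a link in an integral homology sphere, with exterior $X$ and maximal abelian cover $\tilde X$. The Alexander polynomial $\Delta_L$ is the order of the $\Lambda$--module $H_1(\tilde X)$. It is defined up to a unit. We use two standard descriptions of it \cite{Mi,Tu}.
\begin{enumerate}
\item[(I)] It is the torsion of $X$ with coefficients in $Q(\Lambda)$, taken to be zero if $X$ is not acyclic.
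\item[(II)] Take a presentation of $\pi_1(X)$ with one more generator than relators, and delete from its Fox matrix the column of a generator with image $t_i$. The remaining square matrix has determinant $\doteq(t_i-1)\Delta_L$.
\end{enumerate}

\subsection{Diophantine sets}

The theorem of Davis, Putnam, Robinson and Matiyasevich \cite{Mat,Da} states that for every recursively enumerable set $\cA\subset\Z$ there is an integer polynomial $f(a,u_1,\dots,u_p)$ such that
\begin{equation}\label{dprm}
a\in\cA\quad\Longleftrightarrow\quad f(a,u_1,\dots,u_p)=0\ \text{ for some }u_1,\dots,u_p\in\Z.
\end{equation}
Some recursively enumerable sets are not recursive.

\subsection{Results}

Our main result is the following.

\begin{thm}\label{mainthm}
Let $\cA\subset\Z$ be recursively enumerable. For every sufficiently large $n$ there is a Laurent polynomial $\Delta_a(t_1,\dots,t_n)$, whose coefficients are integer polynomials in a parameter $a$, with these properties.
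\begin{enumerate}
\item If $a\in\cA$, then $\Delta_a$ is the Alexander polynomial of a link in $S^3$.
\item If $a\in\Z\setminus\cA$, then $\Delta_a$ is not the Alexander polynomial of any link in any integral homology sphere.
\end{enumerate}
\end{thm}

\begin{cor}\label{maincor}
There is an integer $n_0$ such that, for each $n\geq n_0$, no algorithm decides whether a given element of $\Z[t_1^{\pm1},\dots,t_n^{\pm1}]$ is the Alexander polynomial of a link in $S^3$. Nor is there a computable function of a link polynomial that bounds the least crossing number of a link realizing it.
\end{cor}

The first assertion follows by taking $\cA$ non-recursive. A bound as in the second would reduce the first problem to a finite search.

The polynomials $\Delta_a$ are not excluded by any congruence.

\begin{thm}\label{congthm}
The family in Theorem \ref{mainthm} can be chosen so that, for all integers $a$ and $M\geq1$, the polynomial $\Delta_a$ is congruent modulo $M$ to the Alexander polynomial of a link in $S^3$. These links, and those in Theorem \ref{mainthm}(1), all have the same linking numbers. Every $\Delta_a$ is symmetric, and $\Delta_a|_{t_i=1}$ is divisible by $\lambda_i-1$ for each $i$.
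\end{thm}

The paper is arranged as follows. Section \ref{reviewsec} reviews the effect of surgery on the Alexander polynomial, and Section \ref{tracesec} proves (\ref{shape}). Section \ref{stdsec} puts the Fox matrix of an arbitrary link in a standard form. Section \ref{prelimsec} collects three algebraic lemmas and defines $\Delta_a$. Theorems \ref{mainthm} and \ref{congthm} are proved in Sections \ref{mainsec} and \ref{congsec}. The lemma that encodes Diophantine equations is proved in Section \ref{lemmasec}.

\section{Review of equivariant linking numbers}\label{reviewsec}

Let $L_0\subset S^3$ be a link with $\Delta_{L_0}\neq0$, so that its exterior $X$ is acyclic over $Q(\Lambda)$. Let $c,c'$ be 1--cycles in $\tilde X$ with disjoint projections to $X$. Choose a nonzero $h\in\Lambda$ and a 2--chain $F$ with $\partial F=hc$, and set
\[
\lk(c,c')=h^{-1}\sum_{g\in H_1(X)}(F\cdot gc')\,g\ \in Q(\Lambda).
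\]
This is independent of the choices, linear in $c$, and satisfies $\lk(c',c)=\overline{\lk(c,c')}$.

Let $\gamma=\gamma_1\cup\dots\cup\gamma_p$ be a framed link in $X$ whose components are null-homologous in $X$, and choose a lift of each component to $\tilde X$. The linking numbers of the lifts with their push-offs form a hermitian matrix $\cL$. Write $\cL_0$ for the ordinary linking matrix of $\gamma$ in $S^3$. The next statement is a form of the construction in \cite{Le,Ba}.

\begin{prop}\label{surgprop}
Let $H$ be a hermitian $p\times p$ matrix over $\Lambda$ such that $\cL_0+H(1)$ is diagonal with entries $\pm1$. Then there is a link $L\subset S^3$, with the same linking numbers as $L_0$, such that $\Delta_L\doteq\Delta_{L_0}\det(\cL+H)$.
\end{prop}

\begin{proof}
Let $E_{ij}$ denote the matrix units. The matrix $H$ is a sum of matrices $\pm(gE_{ij}+g^{-1}E_{ji})$, with $g$ a monomial and possibly $i=j$, and matrices $\pm E_{ii}$. We can add one of the first kind to $\cL$ by pushing a finger of $\gamma_i$ along a path determined by $g$ and through $\gamma_j$, carrying the framing along. We can add one of the second kind by changing a framing. Each move changes $\cL_0$ by the value at 1 of the matrix added. So we may assume that $H=0$ and $\cL_0=\diag(\pm1)$.

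By \cite{MN}, a link in $S^3$ whose linking numbers vanish becomes an unlink after finitely many delta moves. Each move can be performed in a thin neighborhood of a tripod, hence in a ball missing $L_0$. A delta move consists of two crossing changes, of opposite signs, between the same two strands in this ball. It therefore changes neither $\cL$ nor $\cL_0$. So we may also assume that $\gamma$ is an unlink in $S^3$.

Surgery on $\gamma$ now gives $S^3$ again, and turns $L_0$ into a link $L$ with exterior $X'$. The linking numbers are unchanged because $\gamma$ is null-homologous in $X$. Let $X^\circ$ be the complement in $X$ of a neighborhood of $\gamma$. Since $X$ is acyclic, $H_1(X^\circ;Q(\Lambda))$ has the meridians of $\gamma$ as a basis, $H_2(X^\circ;Q(\Lambda))$ has the $p$ new boundary tori as a basis, and the other groups vanish. Each of $X$ and $X'$ is obtained from $X^\circ$ by adding $p$ 2--cells and $p$ 3--cells. In both cases the relative classes of the 3--cells have the tori as boundaries. The 2--cells are attached along the meridians for $X$, and along the framing curves for $X'$. The matrix expressing the framing curves in terms of the meridians is $\cL$. The formula follows from (I) and the multiplicativity of torsion.
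\end{proof}

\section{A trace formula for link polynomials}\label{tracesec}

Fix $m,N\geq1$ and put $n=N+m+2$. From now on the variables are called
\[
t,\quad x_1,\dots,x_m,\quad z,\quad y_1,\dots,y_N,
\]
and $K_u$ is the component of a link that corresponds to the variable $u$. We write $\Lambda_0=\Z[t^{\pm1},x_1^{\pm1},\dots,x_m^{\pm1}]$.

The \emph{standard link} $L_0$ is a connected sum of Hopf links. The components $K_t$ and $K_z$ form a Hopf link, the $K_{x_j}$ are small meridians of $K_t$, and the $K_{y_i}$ are small meridians of $K_z$. A Hopf summand along $K_u$ multiplies the Alexander polynomial by $u-1$, so
\[
\Delta_{L_0}\doteq(t-1)^m(z-1)^N.
\]
Remove a neighborhood of $K_t$ large enough to contain the $K_{x_j}$. What remains of the exterior is $P\times S^1$, where $P$ is a disk spanning $K_z$ with $N+1$ holes, and the circle factor represents $z$. The planar surface $P$ is our level surface.

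Put $y_0=t$. Let $e_0,\dots,e_N$ be standard loops around the holes of $P$, based on the outer boundary, with $e_i$ representing $y_i$. We regard them as chains with coefficients in $\Lambda$. Move the base point of the second argument slightly along the boundary and count crossings. For a suitable order of the loops and orientation of $P$, the equivariant intersection numbers are
\[
\langle e_i,e_i\rangle=1-y_i,\qquad
\langle e_i,e_j\rangle=(1-y_i)(1-\bar y_j)\ \ (i<j),\qquad
\langle e_i,e_j\rangle=0\ \ (i>j).
\]
The chains $v_i=(1-t)e_i-(1-y_i)e_0$, for $1\leq i\leq N$, are cycles. Expanding, we find that their intersection matrix is $\Omega=\sigma-\sigma^*$, where $\sigma$ is the upper triangular matrix
\begin{equation}\label{sigma}
\sigma_{ii}=(1-t)(1-y_i),\qquad \sigma_{ij}=(1-t)(1-y_i)(1-\bar y_j)\quad(i<j).
\end{equation}

We will need the determinant of $\Omega$. Divide row $i$ by $(1-t)(1-y_i)$ and column $j$ by $1-\bar y_j$. The result has entries 1 above the diagonal, $\bar t$ below it, and $d_j=(1-\bar t\bar y_j)/(1-\bar y_j)$ on it. Such a matrix has determinant $\big(\prod(d_j-\bar t)-\bar t\prod(d_j-1)\big)/(1-\bar t)$. Hence
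\begin{equation}\label{detomega}
\det\Omega\doteq(t-1)^{2N-1}(ty_1\cdots y_N-1)\prod_{i}(y_i-1).
\end{equation}

\begin{thm}\label{tracethm}
Let $A$ be a hermitian $p\times p$ matrix over $\Lambda$ such that $A(1)$ is diagonal with entries $\pm1$. Let $W$ be any $p\times N$ matrix over $\Lambda$, and put $\Theta=W^*A^{-1}W$. Then there is a link $L\subset S^3$, with the same linking numbers as $L_0$, such that
\[
\Delta_L\doteq(t-1)^m\det A\,\det\big((z-1)+(z\sigma-\sigma^*)\Theta\big).
\]
\end{thm}

Expanding the last determinant in powers of $z-1$ gives (\ref{shape}).

\begin{proof}
Let $w,w'$ be cycles in $P$ with coefficients in $\Lambda$. Place $w$ at level 0 and $w'$ at level $\frac12$. Then $(z-1)w$ bounds $w\times[0,1]$, so after choosing the orientation of $S^3$ suitably we have
\begin{equation}\label{levels}
\lk(w\times0,\,w'\times\tfrac12)=\frac{\langle w,w'\rangle}{z-1}.
\end{equation}
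The projections of these two cycles lie in disjoint disks, so their ordinary linking number in $S^3$ is zero.

Put $w_j=\sum_iW_{ji}v_i$. Since $\tilde X$ is connected, there is a framed link $\gamma$ of null-homologous curves such that a lift of $\gamma_j$ is homologous in $\tilde X$ to $w_j\times0$, and hence to $w_j\times\frac12$. When a cycle is changed by a boundary, its linking numbers change by equivariant intersection numbers. These lie in $\Lambda$, and their values at 1 are the changes in the ordinary linking numbers. By (\ref{levels}), the matrix $\cL-W\Omega W^*/(z-1)$ therefore has entries in $\Lambda$ and takes the value $\cL_0$ at 1.

The matrix
\[
\beta=\frac{z\sigma-\sigma^*}{z-1}=\sigma+\frac{\Omega}{z-1}
\]
is hermitian, and $\sigma(1)=0$. So $H=A+W\beta W^*-\cL$ is hermitian, has entries in $\Lambda$, and satisfies $\cL_0+H(1)=A(1)$. Proposition \ref{surgprop} gives a link with
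\[
\Delta_L\doteq\Delta_{L_0}\det(A+W\beta W^*)=\Delta_{L_0}\det A\,\det(1+\beta\Theta).\qedhere
\]
\end{proof}

We apply this to a special kind of $\Theta$.

\begin{defn}
A matrix $G$ over a commutative ring $R$ \emph{factors through $R^k$} if $G=VU$, where $V$ and $U$ are matrices over $R$ and $V$ has $k$ columns.
\end{defn}

Fix $k\geq1$ and a symmetric $N\times N$ integer matrix $\Pi$, and put
\[
\ell=t-2,\qquad q=(t-1)^m(\ell\bar\ell)^k.
\]
For an $N\times N$ matrix $G$ over $\Z[x_1^{\pm1},\dots,x_m^{\pm1}]$ of rank at most $k$, define
\begin{equation}\label{deltadef}
\Theta(G)=\Pi+\frac{G}{\ell}+\frac{G^*}{\bar\ell},\qquad
\Delta(G)=q\,\det\big((z-1)+(z\sigma-\sigma^*)\Theta(G)\big).
\end{equation}
A minor of $\Theta(G)$ is an integer combination of products of a minor of $\Pi$, a minor of $G/\ell$ and a minor of $G^*/\bar\ell$. Minors of $G$ of size greater than $k$ vanish. It follows that $(\ell\bar\ell)^k$ times any minor of $\Theta(G)$ lies in $\Lambda_0$. It also follows that $\Delta(G)$ lies in $\Lambda$, and is given by a fixed polynomial over $\Lambda$ in the entries of $G$ and $G^*$.

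\begin{cor}\label{realcor}
If $G$ factors through $\Z[x_1^{\pm1},\dots,x_m^{\pm1}]^k$, then $\Delta(G)$ is the Alexander polynomial of a link in $S^3$ with the same linking numbers as $L_0$.
\end{cor}

\begin{proof}
Write $G=VU$. Every symmetric integer matrix is a signed sum of matrices $w^Tw$, with $w$ an integer row vector. So $\Pi=W_0^TA_0W_0$, with $W_0$ integral and $A_0$ a nonempty diagonal matrix with entries $\pm1$. Set
\[
A=\begin{pmatrix}0&\ell\,1_k&0\\ \bar\ell\,1_k&0&0\\0&0&A_0\end{pmatrix},\qquad
W=\begin{pmatrix}U\\V^*\\W_0\end{pmatrix}.
\]
Then $W^*A^{-1}W=\Theta(G)$ and $\det A=\pm(\ell\bar\ell)^k$. Since $\ell(1)=-1$, the form $A(1)$ is unimodular, odd and indefinite. It is therefore diagonalized by an invertible integer matrix $B$ \cite[Chapter V]{Ser}. Apply Theorem \ref{tracethm} to $BAB^T$ and $BW$.
\end{proof}

\section{Standardization of the Fox matrix}\label{stdsec}

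To prove a converse we must deal with a link about which nothing is known except its polynomial. The following standard form will be enough. For a component $K_u$, let $\lambda_u$ be the monomial represented by its longitude, and abbreviate $\lambda_{y_i}$ to $\lambda_i$.

\begin{prop}\label{stdprop}
Let $L$ be an $n$--component link in an integral homology sphere. There are matrices $U,V,A$ over $\Lambda$, with $A$ square, such that
\begin{equation}\label{fox}
(t-1)\Delta_L\doteq\det\begin{pmatrix}\diag(1-\lambda_i)&\diag(y_i-1)\,V\\U&A\end{pmatrix}.
\end{equation}
Moreover $\lambda_u-1$ divides $(t-1)\Delta_L|_{u=1}$ for every variable $u\neq t$.
\end{prop}

\begin{proof}
Let $\partial_-X$ be the union of the boundary tori of the exterior other than that of $K_t$. Then $X$ is obtained from a collar of $\partial_-X$ by adding 1--handles and 2--handles. Give each torus of $\partial_-X$ the cell structure with one vertex, a meridian $\mu_u$, a longitude $l_u$ and one face. Collapsing a maximal tree gives a presentation of $\pi_1(X)$ whose generators include the $\mu_u$ and $l_u$, and whose relators include the commutators $[\mu_u,l_u]$. It has one more generator than relators, because $\chi(X)=0$. Add a meridian of $K_t$ as a new generator, with a relator defining it, and delete its column from the Fox matrix. By (II), what is left has determinant $\doteq(t-1)\Delta_L$.

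The row of $[\mu_u,l_u]$ has the entry $1-\lambda_u$ in the column of $\mu_u$, the entry $u-1$ in the column of $l_u$, and zeros elsewhere. This proves the divisibility. Listing first the rows of $[\mu_{y_i},l_{y_i}]$ and the columns of $\mu_{y_i}$ gives (\ref{fox}).
\end{proof}

We will compare (\ref{fox}) with (\ref{deltadef}) near the subtorus $z=y_1=\dots=y_N=1$. Let $I\subset\Lambda$ be the ideal generated by $z-1$ and the $y_i-1$. The graded ring $\bigoplus I^j/I^{j+1}$ is the polynomial ring $\Lambda_0[s,s_1,\dots,s_N]$, where $s$ and $s_i$ are the classes of $z-1$ and $y_i-1$. The \emph{initial form} of a nonzero element of $\Lambda$ is its class in the lowest degree in which that class is nonzero. Initial forms are multiplicative.

Put $\omega=2-t-\bar t$. By (\ref{sigma}) we have $z\sigma-\sigma^*\equiv-\omega\diag(y_i-1)$ modulo $I^2$. So, writing $\Theta=\Theta(G)$, the initial form of $\Delta(G)$ is
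\begin{equation}\label{initial}
q\,\det\big(s-\omega\diag(s_i)\,\Theta\big).
\end{equation}

\begin{prop}\label{minorprop}
Suppose that $N\geq m+3$ and $\det\Theta\neq0$, and that $\Delta_L\doteq\Delta(G)$ for a link $L$ in an integral homology sphere. Then there are matrices $U,V,A$ over $\Lambda_0$, with $\det A\doteq(t-1)q$, such that $\omega^{-1}VA^{-1}U$ has the same principal minors as $\Theta$.
\end{prop}

\begin{proof}
We first show that there is a sign $\epsilon$ with $\lambda_i=z^\epsilon$ for all $i$.

Set all the $y_i$ equal to 1, and let $\lambda_i'$ be the resulting value of $\lambda_i$. Then $\sigma$ becomes zero, and (\ref{fox}) shows that $\prod_i(\lambda_i'-1)$ divides
\[
(t-1)^{m+1}(\ell\bar\ell)^k(z-1)^N.
\]
Hence each $\lambda'_i$ is $z^{\pm1}$ or $t^{\pm1}$, and the second case occurs for at most $m+1$ values of $i$. So at least two of the $K_{y_i}$ have linking number $\pm1$ with $K_z$.

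It follows that $\lambda_z-1$ is irreducible and involves at least two of the $y_i$. By Proposition \ref{stdprop} it divides
\[
(t-1)\Delta(G)|_{z=1}=(t-1)\,(q\det\Theta)\,\det\Omega .
\]
The factor $q\det\Theta$ is a nonzero element of $\Lambda_0$. So (\ref{detomega}) forces $\lambda_z=(ty_1\cdots y_N)^\epsilon$ with $\epsilon=\pm1$. Thus every $K_{y_i}$ has linking number $\epsilon$ with $K_z$, and $\lambda_i'=z^\epsilon$ for all $i$.

Next let $i\neq j$, and let $\nu$ be the linking number of $K_{y_i}$ and $K_{y_j}$. Set all the $y$ variables except $y_j$ equal to 1. Then $z^\epsilon y_j^\nu-1$ divides what is left of $(t-1)\Delta(G)$. Taking initial forms and using (\ref{initial}), we see that $\epsilon s+\nu s_j$ divides $s^{N-1}(s-\omega\Theta_{jj}s_j)$ over $Q(\Lambda_0)$. So either $\nu=0$ or $\epsilon\nu=-\omega\Theta_{jj}$. The function $\omega\Theta_{jj}$ vanishes at $t=1$, so $\nu=0$ in both cases. This proves that $\lambda_i=z^\epsilon$.

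The first $N$ rows of the matrix in (\ref{fox}) now have entries in $I$. Reduce $U,V,A$ modulo $I$, keeping the same names. Comparing classes in $I^N/I^{N+1}$ gives
\[
\det\begin{pmatrix}-\epsilon s\,1_N&\diag(s_i)\,V\\U&A\end{pmatrix}
\doteq(t-1)\,q\,\det\big(s-\omega\diag(s_i)\,\Theta\big),
\]
up to a unit of $\Lambda_0$. The coefficient of $s^N$ shows that $\det A\doteq(t-1)q$. Dividing by this coefficient, we obtain
\[
\det\big(s+\epsilon\diag(s_i)\,VA^{-1}U\big)=\det\big(s-\omega\diag(s_i)\,\Theta\big).
\]
The coefficients of the monomials in $s,s_1,\dots,s_N$ on the two sides are the principal minors of $\epsilon VA^{-1}U$ and of $-\omega\Theta$. Replacing $V$ by $-\epsilon V$ completes the proof.
\end{proof}

\section{Preliminary calculations}\label{prelimsec}

Put $\cO=\Z[\frac16]$ and $\xi_j=x_j-1$, and write $\xi=(\xi_1,\dots,\xi_m)$. The first lemma is where Diophantine equations enter.

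\begin{lemma}\label{keylemma}
Let $\cA\subset\Z$ be recursively enumerable. There are positive integers $m,k,N_0$, with $m\geq4$ and $2N_0\geq m+2$, and an $N_0\times N_0$ matrix $G_a$ over $\Z[a,\xi]$, such that the following hold for every integer $a$.
\begin{enumerate}
\item If $a\in\cA$, then $G_a$ factors through $\Z[\xi]^k$.
\item If $G_a$ factors through $\cO[[\xi]]^k$, then $a\in\cA$.
\item For every $M\geq1$, the matrix $G_a$ is congruent modulo $M$ to a matrix that factors through $\Z[\xi]^k$.
\item Setting $\xi_4=\dots=\xi_m=0$ turns $G_a$ into a matrix of rank $k$ that is independent of $a$.
\end{enumerate}
\end{lemma}

The proof is postponed to Section \ref{lemmasec}. By (3), the minors of $G_a$ of size $k+1$ are divisible by every integer. So $G_a$ has rank $k$ for all $a$.

Let $N$ be any integer with $N\geq2N_0+1$, so that $N\geq m+3$. Form the $N\times N$ matrix
\[
\hat G_a=\begin{pmatrix}G_a&G_a&0\\G_a&G_a&0\\0&0&0\end{pmatrix}.
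\]
It factors through $R^k$ exactly when $G_a$ does. Its last row and column are zero, and deleting any one row or column does not lower its rank.

\begin{lemma}\label{genlemma}
There is a symmetric matrix $\Pi$, all of whose entries are powers of $2$, such that $\Theta=\Theta(\hat G_a)$ has the following properties for every integer $a$.
\begin{enumerate}
\item The entries of $\Theta$, its $2\times2$ minors and its determinant are nonzero.
\item Every minor of $\Theta$ of size $N-1$ has a pole of order exactly $k$ along $t=2$.
\end{enumerate}
\end{lemma}

\begin{proof}
The poles have order at most $k$. So it suffices to verify both statements after setting $\xi_4=\dots=\xi_m=0$, which removes the dependence on $a$. We show that each of the finitely many conditions says that some nonzero polynomial in the entries $\Pi_{ij}$, $i\leq j$, does not vanish. The set of powers of 2 is infinite, so the lemma will follow.

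In (1), the part of highest degree of the polynomial is a minor of the generic symmetric matrix, which is nonzero.

For (2), write $\hat G_a=VU$ over the field $\mathbb K=\Q(\xi_1,\xi_2,\xi_3)$, where $V$ has $k$ columns. Let $S,S'$ be sets of $N-1$ indices. The submatrices $V_S$ and $U_{S'}$, formed from the rows in $S$ and the columns in $S'$, have rank $k$. We have
\[
(-\ell)^k\det\Theta_{S,S'}=\det\begin{pmatrix}(\Pi+\hat G_a^*/\bar\ell)_{S,S'}&V_S\\U_{S'}&-\ell\,1_k\end{pmatrix}.
\]
At $t=2$, the part of the right side of degree $N-1-k$ in $\Pi$ is
\[
\det\begin{pmatrix}\Pi_{S,S'}&V_S\\U_{S'}&0\end{pmatrix}.
\]
This is nonzero exactly when the bilinear form $\Pi$ pairs the subspaces $\ker V_S^T$ and $\ker U_{S'}$ of $\mathbb K^N$ perfectly. The two subspaces have the same dimension. Choose a basis $\{b_i\}$ of their intersection, and extend it by $\{c_j\}$ and $\{c_j'\}$ to bases of the two. All these vectors are independent. So there is a symmetric form with $b_i\cdot b_i=c_j\cdot c_j'=1$ and all other products among them zero, and this form gives a perfect pairing. Hence the polynomial is nonzero.
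\end{proof}

\begin{defn}\label{familydef}
With $\Pi$ as in Lemma \ref{genlemma}, put $\Delta_a=\Delta(\hat G_a)$.
\end{defn}

By the remarks after (\ref{deltadef}), the coefficients of $\Delta_a$ are integer polynomials in $a$. The number of variables is $n=N+m+2$, which can be any integer that is at least $2N_0+m+3$.

The last lemma will be used twice.

\begin{lemma}\label{freelemma}
Let $R$ be a power series ring over $\cO$ in finitely many variables, and let $A$ be a square matrix over $R[[\tau]]$. Suppose that $\coker A$ is finitely generated over $R$, and that $\det A$ is nonzero in $(R/\mathfrak n)[[\tau]]$ for every maximal ideal $\mathfrak n\subset R$. Then $\coker A$ is a free $R$--module. Its rank is the order of vanishing of $\det A$ in $(R/\mathfrak n)[[\tau]]$.
\end{lemma}

\begin{proof}
The ring $R$ is Noetherian, so $R[[\tau]]$ is flat over $R$ and $R[[\tau]]\otimes_RR/\mathfrak n=(R/\mathfrak n)[[\tau]]$. The matrix $A$ is injective, so it gives a flat resolution of $\coker A$. It remains injective modulo $\mathfrak n$. Thus $\mathrm{Tor}^R_1(\coker A,R/\mathfrak n)=0$ for all $\mathfrak n$, and $\coker A$ is projective. Finitely generated projective $R$--modules are free, because $\cO$ is a principal ideal domain and the variables lie in the Jacobson radical of $R$. The rank is the dimension of the cokernel of $A$ over $(R/\mathfrak n)[[\tau]]$, which is the order of its determinant.
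\end{proof}

\section{Proof of Theorem \ref{mainthm}}\label{mainsec}

If $a\in\cA$, then $\hat G_a$ factors through $\Z[\xi]^k$ by Lemma \ref{keylemma}(1). Corollary \ref{realcor} shows that $\Delta_a$ is the Alexander polynomial of a link in $S^3$.

Conversely, suppose that $\Delta_a\doteq\Delta_L$ for a link $L$ in an integral homology sphere. We must show that $a\in\cA$. Write $\Theta=\Theta(\hat G_a)$. Proposition \ref{minorprop} gives matrices $U,V,A$ over $\Lambda_0$, with $\det A\doteq(t-1)q$, such that
\[
\Xi=\omega^{-1}VA^{-1}U
\]
has the same principal minors as $\Theta$. We use the following result \cite{Lo}.

\begin{thm}[Loewy]
Let $\Theta$ and $\Xi$ be $N\times N$ matrices over a field, $N\geq4$, with equal corresponding principal minors of all sizes. Suppose that $\Theta$ is irreducible. Suppose also that, for every partition of the indices into two sets $S,S'$ of at least two elements each, one of $\Theta_{S,S'}$ and $\Theta_{S',S}$ has rank at least two. Then $\Xi$ or $\Xi^T$ equals $D\Theta D^{-1}$ for an invertible diagonal matrix $D$.
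\end{thm}

Here a matrix is irreducible if no permutation of the indices makes it block triangular. The hypotheses hold by Lemma \ref{genlemma}(1). The transpose of $\Xi$ has the same form as $\Xi$, so we may assume that
\[
\Xi=D\Theta D^{-1},\qquad D=\diag(d_1,\dots,d_N),\quad d_i\in Q(\Lambda_0),\quad d_N=1.
\]

Let $R=\cO[[\xi]]$, and embed $\Lambda_0$ in $R[[\tau]]$ by $t=2+\tau$ and $x_j=1+\xi_j$. Then $\ell=\tau$. The elements $t-1$, $\bar\ell$ and $\omega$ have constant terms $1$, $-\frac32$ and $-\frac12$, so they are units. (This is the reason for inverting 6.) Therefore
\begin{equation}\label{detA}
\det A=\tau^k\cdot(\text{unit of }R[[\tau]]).
\end{equation}
Any minor of $VA^{-1}U$, multiplied by $\det A$, is up to sign a minor of
$\left(\begin{smallmatrix}0&V\\U&A\end{smallmatrix}\right)$. So every minor of $\Xi$ lies in $\tau^{-k}R[[\tau]]$.

We claim that each $d_i$ is a unit of $R[[\tau]]$. The last row and column of $\hat G_a$ vanish, so $\Theta_{iN}=\Theta_{Ni}=\Pi_{iN}$, which is a power of 2. Looking at $\Xi_{iN}$ and $\Xi_{Ni}$, we find that both $d_i$ and $d_i^{-1}$ lie in $R[[\tau]][\tau^{-1}]$. As $\tau$ is prime, $d_i$ is a unit of $R[[\tau]]$ times $\tau^{e_i}$ for some $e_i\in\Z$. Now delete row $i$ and column $j$. The resulting minor of $\Xi$ is $d_j/d_i$ times that of $\Theta$. The former has a pole of order at most $k$, and the latter has a pole of order exactly $k$ by Lemma \ref{genlemma}(2). So $e_j\geq e_i$ for all $i$ and $j$. Since $e_N=0$, the claim follows.

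Absorbing $\omega$ and $D$ into $V$ and $U$, we now have
\[
\Theta=V'A^{-1}U'
\]
with $V'$ and $U'$ matrices over $R[[\tau]]$. By (\ref{detA}), $\coker A$ is annihilated by $\tau^k$, so it is finitely generated over $R$. Lemma \ref{freelemma} gives $\coker A\cong R^k$.

Let $\operatorname{Res}$ denote the coefficient of $\tau^{-1}$. The map $v\mapsto\operatorname{Res}(V'A^{-1}v)$, defined on column vectors over $R[[\tau]]$, is $R$--linear and vanishes on the image of $A$. It therefore factors through $\coker A\cong R^k$. Its values on the columns of $U'$ are the columns of $\operatorname{Res}\Theta$, and $\operatorname{Res}\Theta=\hat G_a$ by (\ref{deltadef}). Thus $\hat G_a$ factors through $R^k$, and so does $G_a$. By Lemma \ref{keylemma}(2), $a\in\cA$.\qed

\section{Proof of Theorem \ref{congthm}}\label{congsec}

Fix $a$ and $M$. By Lemma \ref{keylemma}(3), $\hat G_a$ is congruent modulo $M$ to a matrix $G'$ that factors through $\Z[\xi]^k$. Both matrices have rank at most $k$. For such matrices $\Delta(G)$ is a fixed polynomial in the entries of $G$ and $G^*$, so $\Delta_a\equiv\Delta(G')$ modulo $M$. By Corollary \ref{realcor}, $\Delta(G')$ is the Alexander polynomial of a link with the linking numbers of $L_0$. The links in Theorem \ref{mainthm}(1) come from the same corollary.

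For each variable $u$, it follows from (\ref{torres}) that the image of $\Delta_a$ in $\Lambda/(u-1,\lambda_u-1)$ is divisible by every $M$. This quotient is a group ring, hence a free abelian group, so the image is zero. Finally
\[
\Delta_a=q\,(z-1)^N\det(1+\beta\Theta)
\]
with $\beta$ and $\Theta$ hermitian. The conjugate of the determinant is $\det(1+\Theta\beta)=\det(1+\beta\Theta)$, so $\Delta_a$ is symmetric.\qed

\section{Proof of Lemma \ref{keylemma}}\label{lemmasec}

We pass from (\ref{dprm}) to a system of quadratic equations, then to a system of matrix equations, and finally to the matrix $G_a$.

\medskip\noindent\textbf{Quadratic equations.}
For a rational number $u$, consider the equations
\begin{equation}\label{ternary}
7u^2+2=b_1^2+b_2^2+b_3^2,\qquad 6u^2+1=c_1^2+c_2^2+3c_3^2.
\end{equation}
If $u$ is an integer, they have integer solutions. Indeed $7u^2+2$ is congruent to 1, 2 or 6 modulo 8, so the three squares theorem applies. And every positive integer prime to 3 is represented by $c_1^2+c_2^2+3c_3^2$, by a theorem of Dirichlet; see \cite{Di}.

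Conversely, suppose that $u\in\cO$ and that (\ref{ternary}) has a rational solution. If $u$ has 2--adic valuation $-e<0$, then $4^e(7u^2+2)$ is a 2--adic integer congruent to 7 modulo 8. Such a number is not a sum of three squares in $\Q_2$. If $u$ has 3--adic valuation $-e<0$, then $9^e(6u^2+1)$ is a 3--adic integer congruent to 6 modulo 9. But a nonzero $c_1^2+c_2^2$ has even 3--adic valuation, so a value of $c_1^2+c_2^2+3c_3^2$ of valuation one is congruent to 3 modulo 9. Both cases are impossible, so $u\in\Z$.

Let $f$ be as in (\ref{dprm}). The polynomial $\phi(u)=(u^2-13)(u^2-17)(u^2-221)$ has no rational root, but has a root modulo every positive integer. Consider the system consisting of
\[
\phi(u_0)\,f(a,u_1,\dots,u_p)=0
\]
and a copy of (\ref{ternary}), with its own auxiliary unknowns, for each of $u_1,\dots,u_p$. Introduce an unknown equal to $a$, and new unknowns for products, to make all the equations of degree at most two. We obtain a system $\cE_a$, with coefficients in $\Z[a]$, such that:
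\begin{enumerate}
\item[(i)] if $a\in\cA$, then $\cE_a$ has a solution in $\Z$;
\item[(ii)] if $\cE_a$ has a solution in $\cO$, then $a\in\cA$;
\item[(iii)] $\cE_a$ has a solution in $\Z/M$ for all $a$ and $M$.
\end{enumerate}
For (iii), take $u_1=\dots=u_p=0$ and let $u_0$ be a root of $\phi$ modulo $M$. By adding unknowns that appear in no equation, we may assume that the number $r$ of unknowns is at least the number of equations.

\medskip\noindent\textbf{Matrix equations.}
Put $\rho=r+1$. Over a commutative ring $R$, regard a $\rho\times\rho$ matrix $Z$ as a map $R^r\oplus R\to R\oplus R^r$. We impose equations of the form
\begin{equation}\label{riccati}
ZE_j^{01}Z+ZE_j^{00}=E_j^{11}Z+E_j^{10},\qquad j=1,\dots,h.
\end{equation}
For $j=1$, let $E_1^{01}=E_1^{10}=0$, and let $E_1^{00}$ and $E_1^{11}$ be the projections to the first summands of the source and the target. The equation says that $Z$ is block diagonal, with blocks a row vector $v$ and a column vector $w$ of length $r$.

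For each $j>1$, let all four matrices vanish outside their upper right blocks. Call these blocks $Q$, $d$, $-c$ and $-b$, for $E_j^{01}$, $E_j^{00}$, $E_j^{11}$ and $E_j^{10}$ respectively. They have sizes $r\times r$, $r\times1$, $1\times r$ and $1\times1$. The equation then reads
\[
vQw+vd+cw+b=0.
\]
We use $r$ such equations to say that $v=w^T$, and one more for each equation of $\cE_a$. Then $h\leq2r+1$, and (\ref{riccati}) is solvable over $R$ if and only if $\cE_a$ is.

\medskip\noindent\textbf{The matrix.}
Put $m=h+3$, $k=4\rho$ and $N_0=5\rho$. Then $m\geq4$ and $2N_0\geq m+2$. Write $\eta=\xi_3$ and $\zeta_j=\xi_{j+3}$, and let $E^{\alpha\alpha'}=\sum_j\zeta_jE_j^{\alpha\alpha'}$ for $\alpha,\alpha'\in\{0,1\}$. Let
\[
\kappa=\begin{pmatrix}\xi_1\\\xi_2\end{pmatrix},\qquad
\theta=\begin{pmatrix}\xi_2\\-\xi_1\end{pmatrix}\begin{pmatrix}\xi_2&-\xi_1\end{pmatrix},\qquad
\varpi=\begin{pmatrix}1&0\\0&0\end{pmatrix}.
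\]
Then $\theta\kappa=0$, $\kappa^T\theta=0$ and $\theta\varpi\theta=\xi_2^2\theta$. Define the $k\times k$ matrix
\[
\delta=\begin{pmatrix}\delta^{00}&\delta^{01}\\\delta^{10}&\delta^{11}\end{pmatrix}
=\begin{pmatrix}\xi_2^2\,E^{00}\otimes1_2&E^{01}\otimes\varpi\\ \xi_2^2\,E^{10}\otimes\theta&\xi_2^2\,E^{11}\otimes1_2\end{pmatrix},
\]
and set
\[
C=\eta\,1_k-\delta,\quad
J=\begin{pmatrix}1_\rho\otimes\kappa\\0\end{pmatrix},\quad
J'=\begin{pmatrix}0&1_\rho\otimes\kappa^T\end{pmatrix},\quad
G_a=\begin{pmatrix}C&J\\J'&0\end{pmatrix}.
\]
When all the $\zeta_j$ vanish we have $C=\eta\,1_k$. Since $J'J=0$, this proves (4).

For any $\rho\times\rho$ matrix $Z$, the matrix $\cZ=Z\otimes\theta$ satisfies
\begin{equation}\label{bigriccati}
\cZ\delta^{01}\cZ+\cZ\delta^{00}-\delta^{11}\cZ-\delta^{10}
=\xi_2^2\,\big(ZE^{01}Z+ZE^{00}-E^{11}Z-E^{10}\big)\otimes\theta .
\end{equation}
The left side vanishes exactly when the graph of $\cZ$ is invariant under $\delta$.

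\medskip\noindent\textbf{From a solution to a factorization.}
Let $Z$ solve (\ref{riccati}) over $\Z$ or $\Z/M$, and put $\cZ=Z\otimes\theta$ and $\Gamma=\left(\begin{smallmatrix}1&0\\\cZ&1\end{smallmatrix}\right)$. By (\ref{bigriccati}),
\[
\Gamma^{-1}\delta\,\Gamma=\begin{pmatrix}\delta'&\delta^{01}\\0&\delta''\end{pmatrix},
\qquad\delta'=\delta^{00}+\delta^{01}\cZ,\quad\delta''=\delta^{11}-\cZ\delta^{01}.
\]
So $C=VU$, where
\[
V=\Gamma\begin{pmatrix}1&0\\0&\eta-\delta''\end{pmatrix},\qquad
U=\begin{pmatrix}\eta-\delta'&-\delta^{01}\\0&1\end{pmatrix}\Gamma^{-1}.
\]
The identities $\theta\kappa=0$ and $\kappa^T\theta=0$ give $VJ=J$ and $J'U=J'$. Hence
\[
G_a=\begin{pmatrix}V\\J'\end{pmatrix}\begin{pmatrix}U&J\end{pmatrix}.
\]
With (i) this proves (1). With (iii) it proves (3), after lifting the two factors to $\Z[\xi]$.

\medskip\noindent\textbf{From a factorization to a solution.}
Let $R=\cO[[\xi_1,\xi_2,\zeta_1,\dots,\zeta_h]]$, and let $\mathfrak m$ be the ideal generated by the variables. Then $\cO[[\xi]]=R[[\eta]]$. Suppose that $G_a$ factors through $R[[\eta]]^k$. This gives matrices over $R[[\eta]]$, with $V$ and $U$ square, such that
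\[
C=VU,\qquad J=VU',\qquad J'=V'U.
\]

The entries of $\delta$ lie in $\mathfrak m$. So the map $\sum\eta^jp_j\mapsto\sum\delta^jp_j$ is defined, and it identifies $\coker C$ with $R^k$, on which $\eta$ acts as $\delta$. The image of $V$ contains that of $C$. Let $\cP\subset R^k$ be the corresponding submodule. It is invariant under $\delta$, it contains the columns of $J$, and $R^k/\cP=\coker V$. The determinant of $V$ divides $\det C$, which is congruent to $\eta^k$ modulo $\mathfrak m$. Every maximal ideal of $R$ contains $\mathfrak m$, so Lemma \ref{freelemma} shows that $R^k/\cP$ is free. Thus $\cP$ is a direct summand.

Next, $J'$ vanishes on $\cP$. For if $p\in\cP$, then $p=Vp'$ with $p'\in R[[\eta]]^k$, and
\[
J'\adj(C)\,p=V'U\adj(U)\adj(V)\,Vp'=\det(C)\,V'p'.
\]
The left side is a polynomial in $\eta$ of degree less than $k$, whose coefficient of $\eta^{k-1}$ is $J'p$. The polynomial $\det C$ is monic of degree $k$ and congruent to $\eta^k$ modulo $\mathfrak m$. By uniqueness in Weierstrass division, the left side is zero. So $J'p=0$.

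We now identify $\cP/\mathfrak m\cP\subset\cO^k=\cO^{2\rho}\oplus\cO^{2\rho}$. Let $\pi$ be a matrix for the projection of $R^k$ onto the free module $R^k/\cP$. The linear terms of the equation $\pi J=0$ show that $\pi(0)$ vanishes on the first summand $\cO^{2\rho}$. For $p\in\cP$, the linear terms of $J'p=0$ show that $p(0)$ lies in the first summand. So $\cP/\mathfrak m\cP$ is exactly the first summand. By Nakayama's lemma, $\cP$ is the graph of a $2\rho\times2\rho$ matrix $\cZ$ over $R$.

Since $\cP$ contains the columns of $J$ and is annihilated by $J'$, each $2\times2$ block $B$ of $\cZ$ satisfies $B\kappa=0$ and $\kappa^TB=0$. As $\xi_1,\xi_2$ is a regular sequence in $R$, such a block is a multiple of $\theta$. Thus $\cZ=Z\otimes\theta$ for a matrix $Z$ over $R$. The graph is invariant under $\delta$, so (\ref{bigriccati}) gives
\[
\sum_j\zeta_j\big(ZE_j^{01}Z+ZE_j^{00}-E_j^{11}Z-E_j^{10}\big)=0.
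\]
The linear terms of this identity say that the constant term $Z(0)$ solves (\ref{riccati}) over $\cO$. Hence $\cE_a$ has a solution in $\cO$, and $a\in\cA$ by (ii). This proves (2), and with it the lemma.\qed

\end{document}
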